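\documentclass[12pt]{amsart}
\usepackage[hmargin=0.9in,height=8.6in]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assump}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\diff}{{\rm d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\lev}{L\'{e}vy }

\title[Generic regularity and smooth fit]{On generic regularity and the smooth fit principle for optimal stopping problems in general L\'{e}vy models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinite-horizon optimal stopping of an arbitrary \lev process in $\R^d$ with smooth bounded rewards. Every closed set is the stopping region of such a problem. We prove that, nevertheless, for almost every level of the running reward the stopping boundary is a Lipschitz hypersurface outside a closed set of zero $(d-2)$-dimensional Hausdorff measure. On the line there are locally finitely many thresholds, and in the plane there are no singular points. A counterexample shows that singular points can persist in dimension three. Away from the exceptional set, smooth fit is equivalent to regularity for the interior of the stopping region, as conjectured by Alili and Kyprianou. As applications, we find the order of fit at every threshold of almost every one-dimensional problem, and we prove the planar analogue of Schaeffer's conjecture for all symmetric kernels comparable to that of the fractional Laplacian.
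\end{abstract}

\maketitle
\noindent{\small\textbf{Key words:} Optimal stopping; \lev processes; Smooth fit; Gittins index; Generic regularity of free boundaries}

\section{Introduction}

From sequential testing to option pricing, optimal stopping problems are usually solved in three steps. One guesses that the stopping region is bounded by a few thresholds or curves, locates these by continuous or smooth fit, and verifies optimality. Both the guess and the choice of fit condition are normally justified for one problem at a time. This paper asks when they are correct for the whole class of \emph{\lev processes}, in any dimension and with no condition on the shape of the rewards.

For one-dimensional diffusions, the stopping region can be read off a concave majorant \cite{DK}. With jumps, much less is available. Threshold rules are optimal under monotonicity or log-concavity conditions; see, e.g., \cite{CST,LY,MS}. For spectrally negative processes, Egami and Yamazaki \cite{EY} showed that, among threshold rules, the first-order condition is equivalent to continuous or smooth fit. They proposed two-sided regions, games and two-sided jumps as the next problems. Egami and Koike \cite{EK} have since given a solution procedure that allows several continuation intervals in the spectrally negative case. Concerning the choice of fit condition, Alili and Kyprianou \cite{AK} conjectured that smooth fit holds exactly when the boundary point is regular for the interior of the stopping region; see \cite{CI,DP,LY} for results in this direction. No description of the boundary can hold for all smooth rewards, because every closed set occurs as a stopping region (Remark \ref{rem_closed}).

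In this paper, we show that the usual guess is correct for \emph{almost every} problem in dimensions one and two. Subtract a constant $c$ from the running reward, or move along any other strictly monotone family of rewards. For almost every $c$, the stopping boundary is then a locally finite set if $d=1$, and a locally finite union of disjoint Lipschitz curves if $d=2$. In higher dimensions it is a Lipschitz hypersurface outside a closed set of zero $(d-2)$-dimensional measure (Theorem \ref{thm_main}). The conjecture of \cite{AK} holds at every boundary point outside that set (Proposition \ref{prop_fit}). Nothing is assumed about the \lev triplet. In this generality, dimension two is the limit: in $\R^3$ we construct a process and a $C^\infty$ reward whose stopping region fails to be locally connected for a whole interval of values of $c$ (Theorem \ref{thm_counter}).

Our tool is the \emph{Gittins index}. Its sublevel sets are known to be the stopping regions \cite{BE,BF,EKK,KM}. It is also known that translation invariance makes the value function semiconvex; see, e.g., \cite{Sil}. Our observation is that the index itself is semiconvex, with the same constant as the reward. The gap between the value function and the payoff may vanish at the boundary to an order that depends on fine properties of the process. The index divides this factor out, and so the question becomes one about the critical values of a semiconvex function.

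For the classical obstacle problem, generic smoothness of the free boundary is Schaeffer's conjecture \cite{Sch}. It was proved by Monneau \cite{Mon} for $d=2$, and by Figalli, Ros-Oton and Serra \cite{FRS} for $d\le4$. For the fractional Laplacian it is known for $d\le 3$ \cite{CC,FR,FT}. For these two operators, the cited results reach higher dimensions than ours, and we borrow from them the plan of separating singular points that belong to different parameters. Their proofs rely on monotonicity formulas that are not available for other operators. For general kernels, the boundary is understood near its non-degenerate points \cite{CRS,RW}. We are not aware of an earlier theorem that excludes the remaining points generically.

We proceed as follows. Section \ref{sec_problem} sets up the problem and expresses the value function through the index. Section \ref{sec_fit} contains the generic regularity theorem, the results on smooth fit and the counterexample. Section \ref{sec_examples} treats spectrally negative processes, nonlocal obstacle problems and stopping games. Section \ref{sec_conclusion} lists open questions. The longer proofs are in the appendix.

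\section{The Optimal Stopping Problem for General \lev Processes}\label{sec_problem}

Let $X$ be a \lev process in $\R^d$ with $X_0=0$ and generator $\cL$. Let $\cS$ be the set of stopping times of its augmented filtration, with values in $[0,\infty]$. We write $C_b^k$ for the functions with bounded continuous derivatives up to order $k$, and $\cH^j$ for Hausdorff measure; $\cH^0$ counts points. Given $q>0$, $g\in C_b^2$ and $h\in C_b^0$, we consider
\begin{align}\label{problem}
u(x):=\sup_{\tau\in\cS}\E\Big[e^{-q\tau}g(x+X_\tau)1_{\{\tau<\infty\}}+\int_0^\tau e^{-qt}h(x+X_t)\,\diff t\Big],\quad x\in\R^d.
\end{align}
With $f:=h+(\cL-q)g$, Dynkin's formula gives
\begin{align}\label{def_v}
v(x):=u(x)-g(x)=\sup_{\tau\in\cS}\E\int_0^\tau e^{-qt}f(x+X_t)\,\diff t\ \ge 0.
\end{align}
The \emph{stopping region} is $D:=\{v=0\}$.

We use the following standard facts, valid for every bounded continuous $f$; see \cite[Chapter I]{PS}. The function $v$ is continuous, and $\sigma:=\inf\{t\ge0:x+X_t\in D\}$ is optimal. Moreover, for every $\tau\in\cS$,
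\begin{align}\label{dpp}
v(x)\ge\E\Big[\int_0^\tau e^{-qt}f(x+X_t)\,\diff t+e^{-q\tau}v(x+X_\tau)1_{\{\tau<\infty\}}\Big],
\end{align}
with equality when $\tau\le\sigma$.

\begin{remark}\label{rem_closed}
Let $F\subset\R^d$ be closed. Take $h=0$ and a function $g\le0$ in $C_b^\infty$ that vanishes exactly on $F$. Then $u=0$ and $D=F$, whatever the process.
\end{remark}

\subsection{Semiconvex functions}

A function $F$ is \emph{$M$-semiconvex} if $F+M|\cdot|^2/2$ is convex. It is \emph{semiconcave} if $-F$ is $M$-semiconvex for some $M$. For an $M$-semiconvex $F$ on $\R^d$, let $\partial F(x)$ be the set of $p\in\R^d$ such that
\begin{align}\label{subgradient}
F(y)\ge F(x)+p\cdot(y-x)-\frac M2|y-x|^2,\quad y\in\R^d.
\end{align}
This is a translate of the subdifferential of a convex function. It is therefore nonempty, compact and convex, and $x\mapsto\partial F(x)$ has a closed graph. If also $|F|\le M$, the choice $y=x+p/M$ gives $|p|\le2M$, so that $F$ is $2M$-Lipschitz.

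\begin{assump}\label{assump_f}
For some $M>0$, the function $f$ is $M$-semiconvex and $|f|\le M$.
\end{assump}

This holds, for every \lev process, whenever $g\in C_b^4$ and $h\in C_b^2$. It is in force for the rest of the paper.

\subsection{Expressing the value function using the index}

For $\tau\in\cS$ with $\p(\tau>0)>0$, define a probability measure on $\R^d$ by
\[
\mu_\tau(B):=\E\int_0^\tau e^{-qt}1_B(X_t)\,\diff t\Big/\E\int_0^\tau e^{-qt}\,\diff t.
\]
The Gittins index is
\begin{align}\label{def_gamma}
\gamma(x):=\sup_\tau\int f(x+y)\,\mu_\tau(\diff y),\quad x\in\R^d.
\end{align}
For $a\in\R$, let $v^a$ be the function \eqref{def_v} with $f-a$ in place of $f$.

\begin{lemma}\label{lem_index}
The index is $M$-semiconvex and $|\gamma|\le M$. For every $a\in\R$, we have $\{v^a=0\}=\{\gamma\le a\}$. In particular, $D=\{\gamma\le0\}$ and $\partial D\subset\{\gamma=0\}$.
\end{lemma}

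\begin{proof}
The measures $\mu_\tau$ have mass one and do not depend on $x$. Hence every function under the supremum in \eqref{def_gamma} is $M$-semiconvex and bounded by $M$. Both properties pass to the supremum. Next, $v^a(x)>0$ if and only if some $\tau$ has a positive payoff, that is, $\int f(x+y)\mu_\tau(\diff y)>a$ for some $\tau$.
\end{proof}

Let
\[
\sigma_a(x):=\inf\{t\ge0:\gamma(x+X_t)\le a\}\quad\text{and}\quad m_a(x):=\E\int_0^{\sigma_a(x)}e^{-qt}\,\diff t.
\]
The next formula is well known \cite{BE,EKK}. We include its short proof.

\begin{lemma}\label{lem_rep}
We have $v(x)=\int_0^\infty m_a(x)\,\diff a$. In particular, $v\le\max(\gamma,0)\,m_0$.
\end{lemma}

\begin{proof}
The map $a\mapsto v^a(x)$ is convex, being a supremum of affine maps, and it vanishes for $a\ge M$. By Lemma \ref{lem_index}, $\sigma_a(x)$ is optimal for $v^a(x)$. Using this time for the reward $f-b$ gives $v^b(x)\ge v^a(x)-(b-a)m_a(x)$ for all $b$. Thus $-m_a(x)$ is a subgradient at $a$, and integration gives the formula. The bound follows because $m_a\le m_0$ for $a\ge0$, and $m_a(x)=0$ for $a\ge\gamma(x)$.
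\end{proof}

\section{Generic Regularity and Smooth Fit}\label{sec_fit}

We call $x\in\partial D$ \emph{degenerate} if $0\in\partial\gamma(x)$, and \emph{non-degenerate} otherwise. The degenerate points form a closed set. In this section we first show that they are rare. We then study smooth fit at the other points, and finally show that degenerate points can persist when $d\ge3$.

\subsection{Generic regularity}

Consider a family of problems indexed by $c$ in an interval. We attach the subscript $c$ to $f$, $v$, $\gamma$ and $D$, and write $S_c$ for the set of degenerate points of $\partial D_c$.

\begin{assump}\label{assump_family}
All the $f_c$ satisfy Assumption \ref{assump_f} with the same $M$. There is $\kappa>0$ such that $f_c-f_{c'}\ge\kappa(c'-c)$ whenever $c<c'$.
\end{assump}

On bounded intervals, this holds if we replace $h$ by $h-c$, or $g$ by $g+c$.

\begin{theorem}[Generic regularity]\label{thm_main}
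Let $X$ be any \lev process in $\R^d$, and let Assumption \ref{assump_family} hold.
\begin{enumerate}
\item Let $c$ be arbitrary and $x_0\in\partial D_c\setminus S_c$. Near $x_0$, in suitable orthonormal coordinates $y=(y',y_d)$, we have $D_c=\{y_d\le\beta(y')\}$ with $\beta$ Lipschitz and semiconcave. For $d=1$, this means that $D_c$ agrees near $x_0$ with a half-line ending at $x_0$.
\item For almost every $c$, the boundary $\partial D_c$ has locally finite $\cH^{d-1}$ measure.
\item If $d\ge2$, then $\cH^{d-2}(S_c)=0$ for almost every $c$. In particular, if $d=2$, then $S_c$ is empty for almost every $c$.
\item If $d=1$, then $S_c$ is empty for all $c$ outside a set of zero $\cH^{1/2}$ measure.
\end{enumerate}
\end{theorem}

When $S_c$ is empty, (1) and compactness show that every bounded set meets only finitely many components of $\partial D_c$.

The proof has three ingredients. The first is an implicit function argument for a single problem.

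\begin{lemma}\label{lem_graph}
Let $x_0\in\partial D$ be non-degenerate. There are a unit vector $e$ and $k,\delta>0$ such that
\begin{align}\label{monotone}
\gamma(y+re)\ge\gamma(y)+kr\quad\text{whenever $r>0$ and $y,\,y+re\in B(x_0,\delta)$}.
\end{align}
Moreover, $D$ has the form described in Theorem \ref{thm_main}(1), with $e$ as the last coordinate direction.
\end{lemma}

\begin{proof}
Separating $0$ from the compact convex set $\partial\gamma(x_0)$ gives $e$ and $k>0$ with $p\cdot e>k$ on that set. Since $\partial\gamma$ is bounded and has a closed graph, the same inequality holds for all $p\in\partial\gamma(y)$ with $y$ in some ball $B(x_0,\delta)$. The restriction of $\gamma$ to a line parallel to $e$ is Lipschitz. By \eqref{subgradient}, its derivative equals $p\cdot e$ wherever it exists. This proves \eqref{monotone}.

Take $x_0$ as the origin. For small $|y'|$, \eqref{monotone} and the Lipschitz bound show that $\gamma(y',\cdot)$ has exactly one zero $\beta(y')$ in $(-\delta/2,\delta/2)$. They also show that $\beta$ is $(2M/k)$-Lipschitz, and that $\gamma\le0$ exactly on and below its graph. If $y$ and $z$ lie on the graph, semiconvexity gives $\gamma((y+z)/2)\le M|y-z|^2/8$. Hence, by \eqref{monotone},
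\[
\frac{\beta(y')+\beta(z')}2-\beta\Big(\frac{y'+z'}2\Big)\le\frac{M}{8k}|y-z|^2\le\frac M{8k}\Big(1+\frac{4M^2}{k^2}\Big)|y'-z'|^2.
\]
As $\beta$ is continuous, it is semiconcave.
\end{proof}

The second ingredient separates boundary points that belong to different parameters.

\begin{lemma}\label{lem_separation}
If $x\in\partial D_c$ and $x'\in\partial D_{c'}$, then $\kappa|c-c'|\le2M|x-x'|$. If $x\in S_c$ and $x'\in S_{c'}$, then
\begin{align}\label{quadratic}
\kappa|c-c'|\le\frac M2|x-x'|^2.
\end{align}
\end{lemma}

\begin{proof}
Suppose $c<c'$. By \eqref{def_gamma} and Assumption \ref{assump_family}, $\gamma_c\ge\gamma_{c'}+\kappa(c'-c)$ everywhere. Since $\gamma_c(x)=0$, we get $\kappa(c'-c)\le-\gamma_{c'}(x)$. Now $\gamma_{c'}(x')=0$, so the Lipschitz bound gives the first claim. If $x'\in S_{c'}$, then \eqref{subgradient} with $p=0$ gives $-\gamma_{c'}(x)\le M|x-x'|^2/2$.
\end{proof}

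The third ingredient is a form of Sard's theorem under low regularity. Statements of this kind appear in \cite{Bates,FRS,PZ}.

\begin{lemma}\label{lem_sard}
Let $S\subset\R^d$ and $\theta:S\to\R$.
\begin{enumerate}
\item If $\theta$ is Lipschitz, then $\theta^{-1}(c)$ has locally finite $\cH^{d-1}$ measure for almost every $c$.
\item Suppose that $|\theta(x)-\theta(y)|\le C|x-y|^2$ on $S$. If $d\ge2$, then $\cH^{d-2}(\theta^{-1}(c))=0$ for almost every $c$. If $d=1$, then $\cH^{1/2}(\theta(S))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{app_sard}.
\end{proof}

We can now assemble the proof.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Part (1) is Lemma \ref{lem_graph}. By Lemma \ref{lem_separation}, the sets $\partial D_c$ are disjoint, and the function $\theta$ that equals $c$ on $\partial D_c$ is Lipschitz on their union. Lemma \ref{lem_sard}(1) gives (2). By \eqref{quadratic}, the restriction of $\theta$ to $\bigcup_cS_c$ satisfies the hypothesis of Lemma \ref{lem_sard}(2). This gives (3) and (4).
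\end{proof}

\begin{remark}
This proof uses only that the controlled process has the form $x+X_t$ and that the admissible stopping times do not depend on $x$. For the problem \eqref{def_v}, the theorem therefore also describes the stopping region at time zero when the horizon is finite or the exercise dates are discrete.
\end{remark}

\subsection{Smooth fit}

We say that \emph{smooth fit} holds at $x_0\in\partial D$ if $u$ is differentiable at $x_0$. Since $v\ge0=v(x_0)$, this forces $\nabla u(x_0)=\nabla g(x_0)$. A point $x_0$ is \emph{regular} for a set $B$ if $\inf\{t>0:x_0+X_t\in B\}=0$ almost surely.

\begin{proposition}[Smooth fit]\label{prop_fit}
At a non-degenerate point $x_0\in\partial D$, smooth fit holds if and only if $x_0$ is regular for the interior of $D$.
\end{proposition}

\begin{proof}
Sufficiency follows a familiar argument; compare \cite{DP,PS}. Suppose that $x_0$ is regular for the interior. Almost surely, there are arbitrarily small $t$ such that $x_0+X_t$ is an interior point of $D$. For each such $t$, we have $x+X_t\in D$ for all $x$ close enough to $x_0$. Thus $\sigma_0(x)\to0$ almost surely as $x\to x_0$, and so $m_0(x)\to0$. By Lemma \ref{lem_rep},
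\[
0\le v(x)\le2M|x-x_0|\,m_0(x)=o(|x-x_0|).
\]

Suppose next that $x_0$ is not regular for the interior, and take $e,k,\delta$ from Lemma \ref{lem_graph}. Let $T$ be the first time at which $x_0+X$ enters the interior of $D$ or $|X|$ exceeds $\delta/3$. By Blumenthal's law, $T>0$ almost surely. For $t<T$ we have $\gamma(x_0+X_t)\ge0$, because $\{\gamma<0\}$ is an open subset of $D$. For $0<r<\delta/3$, \eqref{monotone} then gives $\gamma(x_0+re+X_t)\ge kr$. Hence $\sigma_a(x_0+re)\ge T$ for $a<kr$, and Lemma \ref{lem_rep} yields
\[
v(x_0+re)\ge kr\,\E\int_0^Te^{-qt}\,\diff t.
\]
So $v$ is not differentiable at its minimum point $x_0$.
\end{proof}

The next lemma bounds from below the rate at which $u$ separates from $g$.

\begin{lemma}\label{lem_ball}
Let $x_0\in\partial D$, $0\ne p\in\partial\gamma(x_0)$, $e:=p/|p|$ and $0<r\le\rho\le|p|/M$. Let $B$ be the open ball of diameter $\rho$ centered at $x_0+(r+\rho)e/2$. Then $x:=x_0+re$ lies in $B$ at distance $r/2$ from $\partial B$, and
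\[
v(x)\ge\frac{|p|r}4\,\E\int_0^{T_B}e^{-qt}\,\diff t,\quad\text{where } T_B:=\inf\{t\ge0:x+X_t\notin B\}.
\]
\end{lemma}

\begin{proof}
Put $z:=x_0+\rho e$. Every $y\in B$ satisfies $|y-z|<\rho-r/2$. By \eqref{subgradient} and $M\le|p|/\rho$,
\[
\gamma(y)\ge\frac{|p|}{2\rho}\big(\rho^2-|y-z|^2\big)>\frac{|p|}{2\rho}\Big(\rho r-\frac{r^2}4\Big)>\frac{|p|r}4.
\]
Thus $\sigma_a(x)\ge T_B$ for $a\le|p|r/4$, and Lemma \ref{lem_rep} applies.
\end{proof}

On the line, the rate is determined by a Wiener--Hopf factor. Let $\ee_q$ be an independent exponential time of rate $q$, and define
\[
H(r):=\p\Big(\inf_{t\le\ee_q}X_t\ge-r\Big),\quad r\ge0.
\]

\begin{proposition}[Order of fit]\label{prop_order}
Let $d=1$ and $A\in D$.
\begin{enumerate}
\item We have $v(A+r)\le C\,rH(r)$ for $0<r\le1$, where $C$ depends only on $X$, $q$ and $M$.
\item If $A$ is a non-degenerate boundary point and $D$ lies locally to its left, then there is $C'>0$ such that $v(A+r)\ge C'rH(r)$ for all small $r>0$.
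\end{enumerate}
The same statements hold on the other side of $A$, with $-X$ in place of $X$.
\end{proposition}

\begin{proof}
See Appendix \ref{app_order}.
\end{proof}

\subsection{Sharpness of the dimension}

The absence of singular points does not extend beyond the plane, even for smooth rewards.

\begin{theorem}[Persistent singularities]\label{thm_counter}
Let $d\ge3$ and $q>0$. There are a compound Poisson process with bounded jumps, a function $f\in C_b^\infty$ and $c_0>0$ with the following property. For $g=0$, $h=f-c$ and every $c\in[0,c_0]$, the stopping region $D_c$ is not locally connected. In particular, $S_c\neq\emptyset$.
\end{theorem}

\begin{proof}
See Appendix \ref{app_counter}.
\end{proof}

The construction follows Whitney's counterexample to Sard's theorem \cite{Whi}, in the additive form of Grinberg \cite{Gri}. Here the roughness has to be produced by the \lev measure, since the reward is smooth. Table \ref{table} collects the results of this section.

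\begin{table}[htbp]
\begin{tabular}{|c|c|c|}
\hline
 & Boundary for almost every $c$ & Smooth fit $\Leftrightarrow$ regularity\\
\hline
$d=1$ & locally finitely many thresholds & at every point\\
$d=2$ & locally finitely many Lipschitz curves & at every point\\
$d\ge3$ & Lipschitz outside $S_c$, which may be nonempty & $\cH^{d-2}$-almost everywhere\\
\hline
\end{tabular}
\medskip
\caption{Generic form of the boundary and of the fit condition.}\label{table}
\end{table}

\section{Examples}\label{sec_examples}

We first return to the processes studied in \cite{EY}. We then turn to the obstacle problem, where the Lipschitz curves can be shown to be continuously differentiable.

\subsection{Spectrally negative processes}

Let $X$ be a real process with no positive jumps and with paths that are not decreasing. Let $W^{(q)}$ be its scale function and $\Phi(q)$ the right inverse of its Laplace exponent. The identities recalled in \cite[Section 2.1]{EY} give
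\[
H(r)=\frac q{\Phi(q)}W^{(q)}(r)-q\int_0^rW^{(q)}(y)\,\diff y\sim\frac q{\Phi(q)}W^{(q)}(r),\quad r\downarrow0.
\]
The corresponding function for $-X$ is $1-e^{-\Phi(q)r}$. Theorem \ref{thm_main} and Proposition \ref{prop_order} give the following, where $\asymp$ means that the ratio stays between positive constants as $r\downarrow0$.

\begin{proposition}
Let Assumption \ref{assump_family} hold. For all $c$ outside an $\cH^{1/2}$-null set, the continuation region is a locally finite union of open intervals with disjoint closures. At each finite lower endpoint $A$ and each finite upper endpoint $A'$ of these intervals,
\[
v_c(A+r)\asymp r\,W^{(q)}(r)\quad\text{and}\quad v_c(A'-r)\asymp r^2.
\]
\end{proposition}

Recall that $W^{(q)}(0)>0$ exactly when $X$ has bounded variation. In that case smooth fit fails at every lower endpoint, and otherwise it holds at all of them. This includes unbounded variation without a Gaussian part, the case left out of the general smooth fit result of \cite{EY}.

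\subsection{The obstacle problem for nonlocal operators}

Let $d\ge2$ and $s\in(0,1)$. Let $X$ be a symmetric pure jump process whose \lev density $K$ satisfies
\begin{align}\label{kernel}
\lambda|y|^{-d-2s}\le K(y)\le\Lambda|y|^{-d-2s},\quad 0<\lambda\le\Lambda.
\end{align}
No homogeneity or continuity of $K$ is assumed. Fix $\varphi\in C_c^4(\R^d)$ with $\max\varphi>0$. For $-\max\varphi<c<0$, consider the undiscounted problem
\[
u_c(x):=\sup_{\tau\in\cS}\E\big[(\varphi(x+X_\tau)+c)1_{\{\tau<\infty\}}\big].
\]
The process is transient, and the probability $\pi(x)$ that $x+X$ ever visits $\operatorname{supp}\varphi$ tends to zero as $|x|\to\infty$. The function $u_c$ is strictly positive. It is the solution, vanishing at infinity, of
\[
\min\{-\cL u_c,\;u_c-\varphi-c\}=0\quad\text{in }\R^d.
\]
The contact set $D_c=\{u_c=\varphi+c\}$ is a compact subset of $\{\varphi>-c\}$. Multiplying $c$ by a smooth cutoff equal to one near $\operatorname{supp}\varphi$ changes neither $u_c$ nor $D_c$, and makes the obstacle compactly supported. We may therefore use two results of Ros-Oton and Weidner \cite[Theorems 1.1 and 1.3]{RW}.
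\begin{enumerate}
\item[(a)] The mean exit time of $x+X$ from a ball $B\ni x$ is at least $C_B\operatorname{dist}(x,\partial B)^s$, with $C_B>0$. This is their Hopf lemma.
\item[(b)] There is $\alpha>0$ such that, at each $x_0\in\partial D_c$, the quantity $\sup_{B(x_0,r)}(u_c-\varphi-c)$ is either comparable to $r^{1+s}$ or $O(r^{1+s+\alpha})$. Near each point of the first kind, $\partial D_c$ is a $C^{1,\alpha}$ hypersurface.
\end{enumerate}

\begin{theorem}[Generic regularity for the obstacle problem]\label{thm_obstacle}
Assume \eqref{kernel}. For almost every $c$, the points of the second kind in (b) form a set of zero $\cH^{d-2}$ measure. If $d=2$, then for almost every $c$ the free boundary $\partial D_c$ is a finite union of disjoint closed $C^{1,\alpha}$ curves.
\end{theorem}

\begin{proof}
We convert some large jumps into discounting. Choose $R\ge1$ such that $\pi(x)\le1/2$ for $|x|\ge R$. Choose an even function $K_1\in C_c^\infty$, supported in $\{|y|>R\}$, with $0\le K_1\le K$ and $q:=\int K_1>0$. Write $X=X^0+X^1$ with independent summands, where $X^1$ is compound Poisson with \lev density $K_1$. Let $\cL^0$ be the generator of $X^0$.

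Dynamic programming at the first jump of $X^1$ shows that $u_c$ is the value function \eqref{problem} for $X^0$, with $g=\varphi+c$ and $h=K_1*u_c$. The corresponding function
\[
f_c=K_1*u_c+(\cL^0-q)\varphi-qc
\]
is bounded in $C_b^2$, uniformly in $c$.

Let $c<c'<0$. Stopping outside $\operatorname{supp}\varphi$ is worse than never stopping, so $u_{c'}-u_c\le(c'-c)\pi$. For any $x$ and any $|y|>R$, at least one of $x+y$ and $x-y$ has norm at least $R$. Since $K_1$ is even,
\[
f_c-f_{c'}\ge(c'-c)\,K_1*(1-\pi)\ge\frac q4(c'-c).
\]
Assumption \ref{assump_family} therefore holds, and Theorem \ref{thm_main} applies to $X^0$.

It remains to show that every non-degenerate point $x_0$ is of the first kind. Apply Lemma \ref{lem_ball} to $X^0$ with a fixed $\rho\le1$. Any jump of $X^1$ takes the process out of $B$. Hence the expectation in that lemma is exactly the mean exit time of $x+X$ from $B$. The balls $B$ for different $r$ are translates of each other, so (a) gives $v_c(x_0+re)\ge Cr^{1+s}$ for small $r$, with $C>0$. This excludes the second alternative in (b).
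\end{proof}

\subsection{Other examples}

If $X$ is a real \lev process, then $(t,X_t)$ is a \lev process in the plane. Theorem \ref{thm_main} thus covers infinite-horizon problems with smooth bounded rewards that depend on time. For almost every $c$, their boundary in the $(t,x)$-plane is a locally finite union of Lipschitz curves. No monotonicity in $t$ or $x$ is needed.

Part (2) of the theorem also extends to stopping games, such as those proposed in \cite[Section 5]{EY}. Let $g_1,g_2\in C_b^3$ and $h\in C_b^1$, and consider the values of $c$ for which $g_1+c\le g_2-c$. A maximizer chooses $\tau$ and a minimizer chooses $\sigma$. The running reward $h$ is paid until $\tau\wedge\sigma$. The terminal payment is $g_1+c$ if $\tau\le\sigma$ and $g_2-c$ otherwise, and all payments are discounted at rate $q$. Let $J_c(x;\tau,\sigma)$ be the expected payoff and $u_c:=\sup_\tau\inf_\sigma J_c$. Then $u_c$ is Lipschitz and $g_1+c\le u_c\le g_2-c$.

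\begin{proposition}
For almost every $c$, the regions $D_c^1:=\{u_c=g_1+c\}$ and $D_c^2:=\{u_c=g_2-c\}$ have boundaries of locally finite $\cH^{d-1}$ measure. If $d=1$, both players therefore use locally finitely many thresholds.
\end{proposition}

\begin{proof}
Put $f_1:=h+(\cL-q)g_1$ and $G:=g_2-g_1$. Both are Lipschitz. By Dynkin's formula, $J_c(x;\tau,\sigma)-g_1(x)-c$ equals
\[
\E\Big[\int_0^{\tau\wedge\sigma}e^{-qt}\big(f_1(x+X_t)-qc\big)\diff t+e^{-q\sigma}\big(G(x+X_\sigma)-2c\big)1_{\{\sigma<\tau\}}\Big].
\]
Hence there is $L$ such that this expression does not increase when $(x,c)$ is replaced by any $(x',c')$ with $c'-c\ge L|x-x'|$. So if $x\in D_c^1$ and $c'-c>L|x-x'|$, then $x'$ is an interior point of $D_{c'}^1$. It follows that $|c-c'|\le L|x-x'|$ for $x\in\partial D_c^1$ and $x'\in\partial D_{c'}^1$. Now apply Lemma \ref{lem_sard}(1). For $D_c^2$, use Dynkin's formula with $g_2$ instead.
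\end{proof}

\section{Concluding Remarks}\label{sec_conclusion}

For every \lev process in dimension one or two, we have shown that almost every problem with smooth bounded rewards has the form that the smooth fit method takes for granted. For these problems, the correct fit condition is decided by regularity. The proof rests on the semiconvexity of the index and needs no ellipticity, scaling or monotonicity formula.

Our assumptions exclude discontinuous and unbounded rewards, such as those in the examples of \cite{EY}. Also, the boundary need not be $C^1$ for a general process; see the end of Appendix \ref{app_counter}. It would be useful to characterize the processes for which corners cannot occur.

Finally, Theorem \ref{thm_counter} concerns one process and one family of rewards. It leaves open whether Theorem \ref{thm_obstacle} gives a boundary without singular points for $d=3$, as it does for the fractional Laplacian \cite{CC}. We also do not know whether perturbations with more parameters remove all degenerate points in every dimension.

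\appendix
\section{Proofs}

\subsection{Proof of Lemma \ref{lem_sard}}\label{app_sard}

The function $\theta$ extends to the closure of $S$ with the same bounds. By exhausting the closure with compact sets, we may assume that $S$ is compact.

For $0<r\le1$, let $\mathcal Q_r$ be the family of closed cubes of the grid of mesh $r$ that meet $S$. It has at most $C_1r^{-d}$ members. For $Q\in\mathcal Q_r$, let $J_Q$ be the smallest interval containing $\theta(S\cap Q)$. Let $n_r(c)$ be the number of $Q$ with $c\in J_Q$. Then $\theta^{-1}(c)$ is covered by $n_r(c)$ cubes. For $j\ge0$, the measure $\cH^j(\theta^{-1}(c))$ is therefore at most a constant times $\liminf_{l\to\infty}r_l^jn_{r_l}(c)$, where $r_l:=2^{-l}$. By Fatou's lemma,
\begin{align}\label{fatou}
\int_\R\liminf_{l\to\infty}r_l^jn_{r_l}(c)\,\diff c\le\limsup_{r\downarrow0}\,r^j\sum_{Q\in\mathcal Q_r}|J_Q|.
\end{align}
If $\theta$ is Lipschitz, then $|J_Q|=O(r)$, and the right-hand side is finite for $j=d-1$. This proves (1).

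For (2), we always have $|J_Q|\le Cdr^2$. Fix an integer $N$ and divide each $Q$ into $N^d$ equal closed subcubes. Call $Q$ \emph{full} if all of them meet $S$. In a full cube, any two points of $S$ are joined by a chain in $S$ with at most $dN$ steps, each of length at most $2\sqrt d\,r/N$. Hence
\[
|J_Q|\le4Cd^2r^2/N\quad\text{if $Q$ is full}.
\]
Every other cube in $\mathcal Q_r$ has a subcube contained in
\[
U_r:=\{x:0<\operatorname{dist}(x,S)\le\sqrt d\,r\}.
\]
There are thus at most $N^dr^{-d}|U_r|$ such cubes. The volume $|U_r|$ tends to zero with $r$, because the bounded sets $U_r$ decrease to the empty set.

It follows that, for $d\ge2$,
\[
\limsup_{r\downarrow0}\,r^{d-2}\sum_{Q\in\mathcal Q_r}|J_Q|\le\frac{4CC_1d^2}N.
\]
Letting $N\to\infty$ and using \eqref{fatou} proves the claim. For $d=1$, the same bounds give
\[
\limsup_{r\downarrow0}\sum_{Q\in\mathcal Q_r}|J_Q|^{1/2}\le C_1(4C/N)^{1/2}.
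\]
The intervals $J_Q$ cover $\theta(S)$, so $\cH^{1/2}(\theta(S))=0$.

\subsection{Proof of Proposition \ref{prop_order}}\label{app_order}

Let $I:=\inf_{t\le\ee_q}X_t$. For $r>0$, put
\[
\tau:=\inf\{t\ge0:X_t<-r\}\quad\text{and}\quad O:=-r-X_\tau\ge0.
\]
Expressions containing $e^{-q\tau}$ are read as zero on $\{\tau=\infty\}$. The events $\{\tau<\ee_q\}$ and $\{I<-r\}$ agree almost surely. On them, the strong Markov property gives $I=X_\tau+I'$, where $I'$ is an independent copy of $I$. This has two consequences.

The first is $H(2r)-H(r)\le H(r)$. The second is the identity of \cite[Corollary 2]{AK}, from which
\[
\E[e^{-q\tau+X_\tau}]\,\E[e^I]=\E[e^I1_{\{I<-r\}}]\ge\E[e^I]-H(r).
\]
For $r\le1$, we deduce
\begin{align}\label{overshoot}
\E\big[e^{-q\tau}(1-e^{-O})\big]\le1-e^r+\frac{e^rH(r)}{\E[e^I]}\le\frac{3H(r)}{\E[e^I]}.
\end{align}

\underline{Proof of (1)}: By \eqref{def_v}, the function $v$ is $(M/q)$-semiconvex and $(2M/q)$-Lipschitz. Let $v'_-$ denote its left derivative. As $A$ is a minimum point, $v'_-(A)\le0$. Semiconvexity then gives
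\begin{align}\label{left}
v'_-(y)\le\frac Mq\min(A-y,2)\le\frac{3M}q\big(1-e^{-(A-y)}\big),\quad y\le A.
\end{align}

Let $x:=A+r$, $\sigma:=\sigma_0(x)$ and $\varepsilon>0$. Apply \eqref{dpp} with the time $\tau\wedge\sigma$, as an equality at $x$ and as an inequality at $x-\varepsilon$. On $\{\sigma\le\tau,\ \sigma<\infty\}$ we have $v(x+X_\sigma)=0\le v(x-\varepsilon+X_\sigma)$. On $\{\tau<\sigma\}$ we have $x+X_\tau=A-O$. Therefore
\[
v(x)-v(x-\varepsilon)\le2M\varepsilon\,\E\int_0^\tau e^{-qt}\,\diff t+\E\Big[e^{-q\tau}\big(v(A-O)-v(A-O-\varepsilon)\big)1_{\{\tau<\sigma\}}\Big].
\]
The first expectation equals $H(r)/q$. Divide by $\varepsilon$ and let $\varepsilon\downarrow0$, using bounded convergence. By \eqref{left} and \eqref{overshoot}\ignorespaces, we obtain $v'_-(A+r)\le CH(r)$ for $r\le1$. Since $H$ is nondecreasing and $v(A)=0$, integration proves (1).

\underline{Proof of (2)}: Here every $p\in\partial\gamma(A)$ is positive, by the proof of Lemma \ref{lem_graph}. Fix such a $p$ and let $\rho:=p/M$. By Lemma \ref{lem_ball}, it is enough to bound $\E\int_0^Te^{-qt}\diff t$ from below by a multiple of $H(r)$. Here $r\le\rho$, and $T$ is the exit time of $X$ from $(-r/2,\rho-r/2)$.

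Let $\ee$ be an independent exponential time of rate $q'\ge q$. Let $\underline X$ and $\overline X$ be the infimum and supremum of $X$ on $[0,\ee]$. Choose $q'$ so large that
\[
\p(\overline X\ge\rho/4)\le\tfrac12\,\p(\underline X\ge-\rho/4).
\]
Let $T_1:=\inf\{t:X_t\ge\rho/2\}$ and $F:=\{T_1<\ee,\ \inf_{t\le T_1}X_t\ge-r/4\}$. By the Wiener--Hopf factorization \cite[Chapter VI]{Ber}, $X_\ee-\underline X$ is independent of $\underline X$ and has the law of $\overline X$. Together with the strong Markov property at $T_1$, this gives
\[
\p(F)\,\p(\underline X\ge-\rho/4)\le\p(\underline X\ge-r/4,\ X_\ee-\underline X\ge\rho/4)=\p(\underline X\ge-r/4)\,\p(\overline X\ge\rho/4).
\]
Thus $\p(F)\le\frac12\p(\underline X\ge-r/4)$. On $\{\underline X\ge-r/4\}\setminus F$ we have $T\ge\ee$. Consequently,
\[
\E\int_0^Te^{-qt}\,\diff t\ge\frac{\p(T\ge\ee)}{q'}\ge\frac{\p(\underline X\ge-r/4)}{2q'}\ge\frac{H(r/4)}{2q'}\ge\frac{H(r)}{8q'}.
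\]

\subsection{Proof of Theorem \ref{thm_counter}}\label{app_counter}

We take $d=3$. For larger $d$, let the process move in the first three coordinates and let $f$ depend only on those.

\underline{Step 1: a function with singular sublevel sets.} Let $\mathcal C\subset[0,1]$ be the Cantor set obtained by repeatedly removing middle fifths. For $n\ge1$, it has $2^{n-1}$ gaps of generation $n$, each of length $\frac15(\frac25)^{n-1}$. Choose a smooth function $\zeta\ge-10$ on $\R$ with
\[
\zeta=0\text{ on }(-\infty,0],\quad\zeta=\tfrac67\text{ on }[1,\infty),\quad\zeta(\tfrac14)=\zeta(\tfrac34)=100,\quad\zeta(\tfrac12)=-10.
\]
For a gap $G$, let $l_G$ be its left endpoint and $n(G)$ its generation. Define
\[
w(t):=\sum_G8^{-n(G)}\zeta\Big(\frac{t-l_G}{|G|}\Big),\quad t\in\R.
\]
The derivatives of different terms have disjoint supports, and $(5/2)^2<8$. So the series converges in $C_b^2$. The function $w$ vanishes on $(-\infty,0]$ and is constant on $[1,\infty)$.

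Let $t\in\mathcal C$ have address $(\epsilon_n)\in\{0,1\}^{\mathbb N}$, where $\epsilon_n=1$ means that $t$ lies to the right of the gap removed from its interval at step $n$. That gap contributes $\frac678^{-n}$ to $w(t)$, and the gaps inside the sibling interval on its left contribute $\frac178^{-n}$. Thus $w(t)=\sum_n\epsilon_n8^{-n}$. By expansion in base eight, the function
\[
F(t):=w(t_1)+2w(t_2)+4w(t_3),\quad t\in\R^3,
\]
maps $\mathcal C^3$ onto $[0,1]$.

Fix $\theta\in[0,1]$ and $t\in\mathcal C^3$ with $F(t)=\theta$. For $n\ge1$, let $G_i$ be the gap removed at step $n$ from the interval containing $t_i$. Then $|w(l_{G_i})-w(t_i)|\le\frac878^{-n}$. Let $R_n$ be the product of the closed middle halves of $G_1$, $G_2$ and $G_3$. We obtain
\[
F-\theta\le(8-70)8^{-n}<0\ \text{ at the center of }R_n,\qquad F-\theta\ge(100-60-8)8^{-n}>0\ \text{ on }\partial R_n.
\]
So $R_n$ contains a connected component of $\{F\le\theta\}$. The boxes $R_n$ converge to $t$ and do not contain it. Hence $\{F\le\theta\}$ is not locally connected at $t$.

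\underline{Step 2: the process and the reward.} Let $b:=\max|w''|$ and $\eta:=1/(168b)$. Let $z_j:=(100,100j,0)$ for $1\le j\le6$, and let $e_1,e_2,e_3$ be the standard basis. Define a positive measure $\nu$ by
\[
\int\phi\,\diff\nu:=\eta\sum_{i=1}^32^{i-1}\int_{-3}^3\Big[\phi(z_i-se_i)\big(w''(s)+b\big)+\phi(z_{i+3}-se_i)\,b\Big]\diff s.
\]
Its mass is $84\eta b=1/2$. Let $X$ be compound Poisson with \lev measure $2q\nu$, so that it jumps at rate $q$. Choose $f\in C_b^\infty$ such that
\begin{align*}
&f(x)=-\eta b\sum_{i=1}^32^{i-1}(x_i^2+9),&&x\in Q:=[-1,2]^3,\\
&f(z_i+y)=y_i,\quad f(z_{i+3}+y)=-y_i,&&y\in[-5,5]^3,\ 1\le i\le3,\\
&f(x)=-1,&&x_1\ge150.
\end{align*}
This is possible because the eight sets involved are at positive distances from each other.

\underline{Step 3: the stopping region.} Let $0\le c\le1/2$. Applying \eqref{dpp} at the first jump gives
\[
v_c(x)=\Big(\frac{f(x)-c}{2q}+\int v_c(x+y)\,\nu(\diff y)\Big)_+.
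\]
Every jump increases the first coordinate by at least $97$. Hence $v_c=0$ on $\{x_1\ge150\}$, and then $v_c=(f-c)_+/(2q)$ on the six boxes $z_j+[-5,5]^3$. Every jump from $Q$ lands in one of these boxes. So a point $x\in Q$ belongs to $D_c$ if and only if
\begin{align}\label{criterion}
f(x)-c+\int\big(f(x+y)-c\big)_+\nu(\diff y)\le0.
\end{align}
For $x\in Q$, Taylor's formula gives
\begin{align*}
\int_{-3}^3(x_i-c-s)_+\big(w''(s)+b\big)\diff s&=w(x_i-c)+\frac b2(3-c+x_i)^2,\\
\int_{-3}^3(s-x_i-c)_+\,b\,\diff s&=\frac b2(3-c-x_i)^2.
\end{align*}
The sum of these is $w(x_i-c)+b(3-c)^2+bx_i^2$. Substituting in \eqref{criterion}, we find
\[
D_c\cap Q=\big\{x\in Q:F(x_1-c,x_2-c,x_3-c)\le b(210c-7c^2)\big\}.
\]
For $c$ in a small interval $[0,c_0]$, the level $b(210c-7c^2)$ lies in $[0,1]$. The set $\mathcal C^3+(c,c,c)$ lies in the interior of $Q$. By Step 1, $D_c$ is not locally connected. By Lemma \ref{lem_graph}, this can happen only at a degenerate boundary point. This completes the proof.

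The same computation produces persistent corners in the plane. Take $z=(100,0)$ and $\nu=\frac12\delta_z$. Let $f(y)=y_1$ and $f(z+y)=y_2$ for $y$ near the origin, and let $f=-1$ on $\{x_1\ge150\}$. For all small $|c|$, \eqref{criterion} shows that $D_c$ agrees near the origin with $\{x_1-c+\frac12(x_2-c)_+\le0\}$.

\begin{thebibliography}{99}\small

\bibitem{AK} L.~Alili and A.~E.~Kyprianou. Some remarks on first passage of \lev processes, the American put and pasting principles. \emph{Ann. Appl. Probab.}, 15:2062--2080, 2005.

\bibitem{BE} P.~Bank and N.~El Karoui. A stochastic representation theorem with applications to optimization and obstacle problems. \emph{Ann. Probab.}, 32:1030--1067, 2004.

\bibitem{BF} P.~Bank and H.~F\"ollmer. American options, multi-armed bandits, and optimal consumption plans: a unifying view. In \emph{Paris-Princeton Lectures on Mathematical Finance 2002}. Springer, 2003.

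\bibitem{Bates} S.~M.~Bates. Toward a precise smoothness hypothesis in Sard's theorem. \emph{Proc. Amer. Math. Soc.}, 117:279--283, 1993.

\bibitem{Ber} J.~Bertoin. \emph{\lev Processes}. Cambridge University Press, 1996.

\bibitem{CRS} L.~Caffarelli, X.~Ros-Oton and J.~Serra. Obstacle problems for integro-differential operators: regularity of solutions and free boundaries. \emph{Invent. Math.}, 208:1155--1211, 2017.

\bibitem{CC} M.~Carducci and R.~Colombo. Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian. Preprint, 2024.

\bibitem{CI} S.~Christensen and A.~Irle. A note on pasting conditions for the American perpetual optimal stopping problem. \emph{Statist. Probab. Lett.}, 79:349--353, 2009.

\bibitem{CST} S.~Christensen, P.~Salminen and B.~Q.~Ta. Optimal stopping of strong Markov processes. \emph{Stochastic Process. Appl.}, 123:1138--1159, 2013.

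\bibitem{DK} S.~Dayanik and I.~Karatzas. On the optimal stopping problem for one-dimensional diffusions. \emph{Stochastic Process. Appl.}, 107:173--212, 2003.

\bibitem{DP} T.~De Angelis and G.~Peskir. Global $C^1$ regularity of the value function in optimal stopping problems. \emph{Ann. Appl. Probab.}, 30:1007--1031, 2020.

\bibitem{EK} M.~Egami and T.~Koike. A potential-theoretic approach to optimal stopping in a spectrally \lev model. arXiv:2506.10538, 2025.

\bibitem{EY} M.~Egami and K.~Yamazaki. On the continuous and smooth fit principle for optimal stopping problems in spectrally negative \lev models. \emph{Adv. in Appl. Probab.}, 46:139--167, 2014.

\bibitem{EKK} N.~El Karoui and I.~Karatzas. Dynamic allocation problems in continuous time. \emph{Ann. Appl. Probab.}, 4:255--286, 1994.

\bibitem{FR} X.~Fern\'andez-Real and X.~Ros-Oton. Free boundary regularity for almost every solution to the Signorini problem. \emph{Arch. Ration. Mech. Anal.}, 240:419--466, 2021.

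\bibitem{FT} X.~Fern\'andez-Real and C.~Torres-Latorre. Generic regularity of free boundaries for the thin obstacle problem. \emph{Adv. Math.}, 433, 2023.

\bibitem{FRS} A.~Figalli, X.~Ros-Oton and J.~Serra. Generic regularity of free boundaries for the obstacle problem. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 132:181--292, 2020.

\bibitem{Gri} E.~L.~Grinberg. On the smoothness hypothesis in Sard's theorem. \emph{Amer. Math. Monthly}, 92:733--734, 1985.

\bibitem{KM} H.~Kaspi and A.~Mandelbaum. \lev bandits: multi-armed bandits driven by \lev processes. \emph{Ann. Appl. Probab.}, 5:541--565, 1995.

\bibitem{LY} Y.-S.~Lin and Y.-C.~Yao. One-sided solutions for optimal stopping problems with logconcave reward functions. arXiv:1710.04339, 2017.

\bibitem{Mon} R.~Monneau. On the number of singularities for the obstacle problem in two dimensions. \emph{J. Geom. Anal.}, 13:359--389, 2003.

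\bibitem{MS} E.~Mordecki and P.~Salminen. Optimal stopping of Hunt and \lev processes. \emph{Stochastics}, 79:233--251, 2007.

\bibitem{PZ} D.~Pavlica and L.~Zaj\'{\i}\v{c}ek. Morse--Sard theorem for d.c. functions and mappings on $\R^2$. \emph{Indiana Univ. Math. J.}, 55:1195--1207, 2006.

\bibitem{PS} G.~Peskir and A.~Shiryaev. \emph{Optimal Stopping and Free-Boundary Problems}. Birkh\"auser, 2006.

\bibitem{RW} X.~Ros-Oton and M.~Weidner. Optimal regularity for nonlocal elliptic equations and free boundary problems. arXiv:2403.07793, 2024.

\bibitem{Sch} D.~G.~Schaeffer. An example of generic regularity for a non-linear elliptic equation. \emph{Arch. Rational Mech. Anal.}, 57:134--141, 1974.

\bibitem{Sil} L.~Silvestre. Regularity of the obstacle problem for a fractional power of the Laplace operator. \emph{Comm. Pure Appl. Math.}, 60:67--112, 2007.

\bibitem{Whi} H.~Whitney. A function not constant on a connected set of critical points. \emph{Duke Math. J.}, 1:514--517, 1935.

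\end{thebibliography}

\end{document}
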